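\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}

\begin{document}

\title{Sharp incidence bounds for tubes, and the two-ends problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Szemer\'edi--Trotter estimate for well-spaced tubes in every dimension. We disprove the two-ends Furstenberg conjecture in every dimension $n\geq 3$, and we prove a sharp substitute in $\R^3$ for shadings made of segments.
\end{abstract}

\maketitle

\section{Introduction}

Estimates of Kakeya type limit the overlap of thin tubes. Fix $n\geq 2$ and a large constant $A$, put $d:=n-1$, and let $\delta\leq 1$ be a power of two. By a \emph{line} we mean a pair $\ell=(x,y)\in\R^d\times\R^d$ with $|x|,|y|\leq A$. We write $\ell(t):=x+ty$ and
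$$T_\ell:=\{(z,t)\in\R^d\times[0,1):|z-\ell(t)|\leq\delta\}.$$
A family $\LL$ of lines is \emph{separated} if its directions $y$ are $\delta$-separated, and \emph{$W$-spaced} if the pairs $(x,y)$ are $1/W$-separated. A \emph{point} is an element $(z,t)$ of $\delta\Z^n$ with $0\leq t<1$. It is \emph{incident} to $\ell$ if $|z-\ell(t)|\leq A\delta$. Let $P_r(\LL)$ be the set of points incident to at least $r$ lines of $\LL$.

A \emph{shading} assigns to each line a set $Y(\ell)=\{(z,t)\in T_\ell:t\in S_\ell\}$, where $S_\ell\subseteq[0,1)$ is a non-empty union of dyadic intervals of length $\delta$. We put $E:=\bigcup_{\ell\in\LL}Y(\ell)$. The shading has \emph{density $\lambda$} if every $|S_\ell|\geq\lambda$. It obeys Wolff's \emph{two-ends condition} \cite{wolff} with exponent $\sigma>0$ if
\begin{equation}\label{two-ends}
|S_\ell\cap I|\leq A|I|^\sigma|S_\ell|\quad\hbox{for all $\ell\in\LL$ and all intervals $I$.}
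\end{equation}
The Kakeya maximal conjecture amounts to the inequality
\begin{equation}\label{te}
|E|\geq c\,\delta^\eps\lambda^\theta\sum_{\ell\in\LL}|Y(\ell)|
\end{equation}
for separated families, with $\theta=n-1$. Let $TE(n,\theta)$ be the statement that \eqref{te} holds for separated families under the extra hypothesis \eqref{two-ends}, for all $\eps,\sigma>0$ and with $c=c(n,A,\eps,\sigma)>0$.

Katz and Tao \cite{kt} attacked the Kakeya problem by comparing a few horizontal slices of $E$, and they found that \eqref{two-ends} lowers the power of $\lambda$ considerably. The Kakeya set conjecture has since been proved in $\R^3$ by Wang and Zahl \cite{wz}, and a manuscript of OpenAI \cite{openai} (see also \cite{xwang}) gives the maximal conjecture in all dimensions, through local smoothing. These results do not say how far the power of $\lambda$ can be lowered. That is a question of Szemer\'edi--Trotter type. The \emph{two-ends Furstenberg conjecture} of Wang and Wu \cite{ww} answers it with the exponent of the lattice examples: it implies\footnote{In \cite{ww} the two-ends condition is imposed at a single length $\delta^{\eps_1}$, and the conclusion loses a factor $\delta^{O(\eps_1)}$. Condition \eqref{two-ends} supplies that hypothesis for every $\eps_1>0$.} $TE(n,\frac{n-1}{2})$.

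We show that the lattice exponent is correct for well-spaced tubes, and incorrect for separated ones.

\begin{theorem}\label{main}
\begin{itemize}
\item[(a)] Let $n\geq 2$ and $\eps>0$, and let $\LL$ be $W$-spaced with $1\leq W\leq 1/\delta$. If $r\geq 2$ and $r\geq\delta^{-\eps}(\delta W^2)^{n-1}$, then
$$\#P_r(\LL)\leq C(n,A,\eps)\,\delta^{-\eps}\,W^2\,\#\LL\;r^{-\frac{n+1}{n-1}}.$$
\item[(b)] $TE(n,\theta)$ is false for $0\leq\theta<\theta_n$, where $\theta_n:=\frac{2(n-1)}{3}$ for odd $n$ and $\theta_n:=\frac{4n-5}{6}$ for even $n$. In particular, the two-ends Furstenberg conjecture is false for every $n\geq 3$.
\item[(c)] Let $n=3$, and let $\LL$ be separated. Suppose that \eqref{two-ends} holds and that every $S_\ell$ is a union of dyadic intervals of length $\tau\geq\delta$. Then
$$|E|\geq c(A,\eps,\sigma)\,\delta^\eps\,\tau^{4/3}\sum_{\ell\in\LL}|Y(\ell)|$$
for every $\eps>0$. No exponent smaller than $4/3$ works for all $\sigma>0$.
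\end{itemize}
\end{theorem}

When $\#\LL\sim W^{2(n-1)}$, the bound in (a) is $\delta^{-\eps}(\#\LL)^{\frac{n}{n-1}}r^{-\frac{n+1}{n-1}}$, which is the count given by the lines with $x,y\in W^{-1}\Z^d$ at rational times. Guth, Solomon and Wang \cite{gsw} proved this bound for $n=2,3$ by Fourier analysis, and to our knowledge it has remained open for $n\geq 4$. Our proof uses only Shannon's inequalities and the differentiability of Lipschitz functions. Its elementary step is the ``two-slices'' argument of \cite{kt}: two points determine a line.

In the plane, $TE(2,\frac12)$ is proved in \cite{ww} from the work of Orponen--Shmerkin \cite{os} and Ren--Wang \cite{rw}. The example behind (b) places lattices, as in Wolff's planar construction \cite{wolff:survey}, inside the twisted geometry of the $SL_2$ lines \cite{kz}, \cite{kwz}. Part (c) shows that in $\R^3$ this example is extremal among shadings that consist of few segments. For such shadings $\lambda$ is essentially $\tau$, and the maximal conjecture gives only $\tau^2$. Part (c) relies on \cite{wz}. Parts (a) and (b) are self-contained, and \cite{openai} is not used.

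Section \ref{notation-sec} fixes notation. In Section \ref{iteration-sec} we iterate the two-slices argument through all scales and obtain an incidence bound, from which we deduce (a) in Section \ref{rich-sec}. Section \ref{example-sec} contains the example, and Section \ref{segment-sec} the proof of (c).

Two questions are not settled here. We do not know whether $TE(n,\theta_n)$ holds, even for $n=3$. We also make no progress on the sums-differences conjecture $SD(1)$ of \cite{kt}, since our iteration needs slices at many different scales.

\section{Notation}\label{notation-sec}

We use $X\lesssim X'$ for $X\leq CX'$, where $C$ may depend on $n$, $A$ and $\sigma$, and $X\sim X'$ for $X\lesssim X'\lesssim X$. We use $X\lessapprox X'$ to mean that $X\leq C_\eps\delta^{-\eps}X'$ for every $\eps>0$. We write $s_+:=\max(s,0)$, and $\II(P,\LL)$ for the number of incidences between a finite set $P$ of points and $\LL$.

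For $a\geq0$, let $[v]_a$ be the number or vector $v$ with each coordinate rounded down to a multiple of the power of two that lies in $(\delta^a/2,\delta^a]$. The resulting partitions are nested.

In Sections \ref{iteration-sec} and \ref{segment-sec} we work with a sequence of configurations for which $\delta\to0$. The symbol $o(1)$ refers to this sequence, and we pass to subsequences freely. All random variables take $\delta^{-O(1)}$ values, and $\HH$ denotes Shannon entropy divided by $\log(1/\delta)$. Suppose that, outside an event of probability $o(1)$, the variable $X'$ determines $X$ up to $\delta^{-s-o(1)}$ possibilities. Then $\HH(X|X')\leq s+o(1)$, and so for every $Z$
\begin{equation}\label{determine}
\HH(Z|X')\leq\HH(Z|X)+s+o(1).
\end{equation}
If $X$ and $X'$ are conditionally independent given $(Z,S)$, then
\begin{equation}\label{submod}
\HH(Z|X,S)+\HH(Z|X',S)\leq\HH(Z|S)+\HH(Z|X,X',S),
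\end{equation}
because the right side minus the left side is the normalized mutual information of $X$ and $X'$ given $S$.

\section{Two-slices iteration}\label{iteration-sec}

This section is devoted to the following incidence bound.

\begin{theorem}\label{incidence}
If $\LL$ is $W$-spaced with $1\leq W\leq1/\delta$, then for every finite set $P$ of points
$$\II(P,\LL)\lessapprox\bigl(1+(\delta W^2)^{n-1}\bigr)\#P+(\#P)^{\frac{2}{n+1}}(W^2\#\LL)^{\frac{n-1}{n+1}}.$$
\end{theorem}

For $W=\delta^{-1/2}$ this gives \eqref{te} with $\theta=\frac{n-1}{2}$ for $W$-spaced families, with no need for \eqref{two-ends}.

The idea is as follows. A point tells us the position of a line very accurately, and its direction not at all. Two slices through a short window of time let us exchange a little accuracy in position for the same accuracy in direction, without losing information about the line. We repeat the exchange in longer and longer windows until the two accuracies agree. Then the spacing hypothesis can be applied.

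Suppose that the theorem fails, and abbreviate $\II:=\II(P,\LL)$. Since $\#\LL\lesssim\delta^{-2d}$, there are $\eps>0$ and a sequence of configurations with $\delta\to0$ in which $\II$ exceeds the right-hand side by a factor $\delta^{-\eps}$. We may assume
$$W=\delta^{-w+o(1)},\qquad\II/\#P=\delta^{-\kappa+o(1)},\qquad\II/\#\LL=\delta^{-k+o(1)}.$$
Then
\begin{equation}\label{failure}
\kappa>\max\bigl(0,\ d(2w-1),\ d(w-k/2)\bigr).
\end{equation}

Let $D_\ell\subset\delta\Z$ be the set of times at which $\ell$ is incident to a point of $P$, so that $\sum_\ell\#D_\ell\sim\II$. We first make these sets uniform, in the usual way (cf.\ \cite{ks}).

\begin{lemma}\label{uniform}
We can discard lines and times, keeping $\sum_\ell\#D_\ell\geq\delta^{o(1)}\II$, so that the following holds for some non-decreasing $1$-Lipschitz function $T$ on $[0,1]$ with $T(0)=0$ and $T(1)\geq k$. For every remaining $\ell$, every $t\in D_\ell$ and every $c\in[0,1]$,
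\begin{equation}\label{branching}
\#\{t'\in D_\ell:[t']_c=[t]_c\}=\delta^{T(c)+o(1)}\#D_\ell,
\end{equation}
with a uniform error term.
\end{lemma}

\begin{proof}
Write $\delta=2^{-m}$. View $D_\ell$ as the set of leaves of a tree of dyadic intervals, using the lengths $2^{-i}$ with $i$ a multiple of $\lceil\sqrt m\rceil$, and finally the length $\delta$. Work upwards from the leaves. At each level, pigeonhole on the number of children and trim, so that all surviving intervals have the same number of children and this number is a power of two. There are $O(\sqrt m)$ levels and each costs a factor $O(\sqrt m)$, so the total cost is $\delta^{-o(1)}$. There are also only $\delta^{-o(1)}$ possible sequences of branching numbers, so we may keep one such sequence.

Let $T_\delta(c)$ be the normalized logarithm of the number of intervals of length $\delta^c$ in the tree, interpolated linearly between levels. It is non-decreasing and $1$-Lipschitz, so a subsequence converges uniformly to a function $T$ satisfying \eqref{branching}. Finally $\#D_\ell\geq\delta^{o(1)}\II/\#\LL$, so $T(1)\geq k$.
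\end{proof}

Choose $(\ell,t)$ uniformly from the remaining pairs with $t\in D_\ell$. On the strip $b\geq0$, $0\leq a-b\leq1$, define
$$Q(a,b):=\bigl([t]_c,\ [\ell([t]_c)]_a,\ [y]_b\bigr),\qquad c:=a-b.$$
Thus $Q(a,b)$ records a window of time of length about $\delta^c$, the position of $\ell$ in that window up to $\delta^a$, and its direction up to $\delta^b$.

If $|a-a'|,|b-b'|\leq h$, then $Q(a,b)$ determines $Q(a',b')$ up to $O(\delta^{-O(h)})$ possibilities. By \eqref{determine} and a diagonal argument, we may assume that
$$K(a,b):=\lim\HH(\ell\,|\,Q(a,b))$$
exists everywhere on the strip and is Lipschitz.

The variable $Q(1,0)$ determines $t$ and takes $O(\#P)$ values, while $(\ell,t)$ is uniform on at least $\delta^{o(1)}\II$ values. The variable $Q(j,j)$ confines $\ell$ to a cube of side $\delta^j$, which contains $O(1+(\delta^jW)^{2d})$ lines. Hence
\begin{equation}\label{boundary}
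K(1,0)\geq\kappa,\qquad K(j,j)\leq2d(w-j)_+.
\end{equation}

\begin{lemma}\label{steps}
Let $c=a-b$ and $0<h\leq1-c$. Then
\begin{align}
K(a+h,b)&\leq K(a,b),\label{horizontal}\\
K(a+h,b)&\leq K(a+h,b+h)+dh.\label{vertical}
\end{align}
If $T'(c)$ exists and is positive, then also
\begin{equation}\label{two-slices}
2K(a+h,b)\leq K(a,b)+K(a+h,b+h).
\end{equation}
\end{lemma}

\begin{proof}
Put $S:=Q(a,b)$ and $X:=Q(a+h,b)$. An error of $\delta^b$ in the direction produces an error of at most $O(\delta^a)$ in the position across a window of length $\delta^c$. So $X$ determines $S$ up to $O(1)$ possibilities. It also determines $Q(a+h,b+h)$ up to $O(\delta^{-dh})$ possibilities, because once $[y]_{b+h}$ is chosen the position is known up to $O(\delta^{a+h})$ across the whole window. Now \eqref{horizontal} and \eqref{vertical} follow from \eqref{determine}.

For \eqref{two-slices}, let $t'$ be a conditionally independent copy of $t$ given $(\ell,[t]_c)$, and form $X'$ from $(\ell,t')$ as $X$ was formed from $(\ell,t)$. The pairs $(\ell,[t]_c)$ and $(\ell,S)$ determine each other, so \eqref{submod} gives
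$$2\HH(\ell|X)\leq2\HH(\ell|X,S)+o(1)\leq\HH(\ell|S)+\HH(\ell|X,X')+o(1).$$
Fix $0<v<h$. Since $T(c+v)>T(c)$, it follows from \eqref{branching} that $|t-t'|\geq\delta^{c+v}$ with probability $1-o(1)$. In that event $X$ and $X'$ give the position of $\ell$, up to $O(\delta^{a+h})$, at two times that are $\gtrsim\delta^{c+v}$ apart. They therefore give $y$ up to $O(\delta^{b+h-v})$, and $\ell([t]_c)$ up to $O(\delta^{a+h-v})$. By \eqref{determine},
$$\HH(\ell|X,X')\leq\HH(\ell\,|\,Q(a+h,b+h))+2dv+o(1).$$
Take the limit, and then let $v\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{incidence}]
Let $\mathcal C\subseteq[0,1]$ be the set where $T'$ exists and is positive, and let $\gamma:=|\mathcal C|$. Since $T'\leq1$, we have $\gamma\geq T(1)\geq k$. By Rademacher's theorem and Lemma \ref{steps}, at almost every $(a,b)$ the function $K$ is differentiable and
\begin{equation}\label{differential}
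\partial_aK\leq0,\qquad\partial_bK\geq-d,\qquad\partial_aK\leq\partial_bK\ \hbox{ if }a-b\in\mathcal C.
\end{equation}

Let $0\leq u\leq1-\gamma$, and choose $\mathcal V\subseteq[0,1]\setminus\mathcal C$ of measure $u$. Let $\beta$ equal $\frac12$ on $\mathcal C$, $1$ on $\mathcal V$, and $0$ elsewhere. For $v\geq0$ consider the path
$$b(c):=v+\int_c^1\beta,\qquad a(c):=b(c)+c\qquad(0\leq c\leq1).$$
The map $(c,v)\mapsto(a,b)$ preserves Lebesgue measure. So for almost every $v$, \eqref{differential} holds at almost every point of the path, and there
$$\frac{\mathrm d}{\mathrm dc}K(a(c),b(c))=(1-\beta)\,\partial_aK-\beta\,\partial_bK\leq d\cdot1_{\mathcal V}(c).$$
Integrate, let $v\to0$, and use \eqref{boundary}. We obtain
$$\kappa\leq2d\,(w-u-\gamma/2)_++d\cdot u.$$
If $(w-\gamma/2)_+\leq1-\gamma$, take $u=(w-\gamma/2)_+$, which gives $\kappa\leq d(w-k/2)_+$. Otherwise take $u=1-\gamma$, which gives $\kappa\leq d(2w-1)$. Both conclusions contradict \eqref{failure}.
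\end{proof}

\section{Rich points}\label{rich-sec}

We now prove Theorem \ref{main}(a). The first term in Theorem \ref{incidence} hides points of very low multiplicity, so these need a separate argument. All statements in this section are trivial when $\delta$ is bounded below, and we assume that it is small.

\begin{lemma}\label{transverse}
Let $\LL$ be $W$-spaced with $W\geq1$. Call a pair $(\ell,t)$, with $\ell\in\LL$ and $t\in\delta\Z\cap[0,1)$, \emph{marked} if some $\ell'\in\LL$ has $|y-y'|\geq1/A$ and $|\ell(t)-\ell'(t)|\leq A\delta$. Then there are $\lessapprox W^2\#\LL$ marked pairs.
\end{lemma}

\begin{proof}
Put $R:=\delta^{-\eps}$. Given $\ell$, call a dyadic interval \emph{heavy} if it contains at least $R$ marked times, and let $m_\ell$ be the number of minimal heavy intervals. Each marked time lies in a maximal non-heavy interval, and this is either $[0,1)$ or a child of a heavy interval. There are $O(m_\ell\log(1/\delta))$ heavy intervals. So $\ell$ has $O(R+Rm_\ell\log(1/\delta))$ marked times.

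The minimal heavy intervals of $\ell$ are disjoint, so at most $W^2$ of them are longer than $W^{-2}$. Consider those of a given length $\tau$, where $\delta\leq\tau\leq W^{-2}$. Each $\ell'$ marks only $O(1)$ times of $\ell$. Hence, at the left endpoint of such an interval, $\gtrsim R$ lines pass within $O(\tau)$ of $\ell$. Now use $\tau$ in place of $\delta$, enlarge $A$, and let $P$ be the set of points incident to $\gtrsim R$ lines. Each of our intervals gives a different incidence between $P$ and $\LL$. Since $\#P\lesssim\II(P,\LL)/R$, the first term of Theorem \ref{incidence} can be absorbed, and $\II(P,\LL)\lessapprox W^2\#\LL$.

Summing over $\tau$ gives $\sum_\ell m_\ell\lessapprox W^2\#\LL$. Since $\eps$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{double}
If $\LL$ is $W$-spaced and $1\leq W\leq\delta^{-1/2}$, then $\#P_2(\LL)\lessapprox W^2\#\LL$.
\end{lemma}

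\begin{proof}
Two distinct lines incident to the same point have $|x-x'|\lesssim|y-y'|+\delta$, and therefore $|y-y'|\gtrsim1/W$. It suffices to count the points that come from pairs with $|y-y'|\sim\phi$, for a fixed dyadic $\phi$ with $1/W\lesssim\phi\leq1$.

Cover $\R^{2d}$ by boundedly overlapping balls of radius $O(\phi)$, so that every such pair lies in one ball. In a ball with centre $\ell_0$, the map $\ell\mapsto(\ell-\ell_0)/\phi$ produces a $\max(1,\phi W)$-spaced family. Each of our points yields a pair that is marked at resolution $\delta/\phi$, with a larger $A$. Each marked pair arises from $O(1/\phi)$ points. By Lemma \ref{transverse}, the number of points is $\lessapprox\phi^{-1}(\phi W)^2\#\LL\leq W^2\#\LL$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
If $r\geq\delta^{-\eps/10}$, apply Theorem \ref{incidence} to $P=P_r(\LL)$. We have $\II(P,\LL)\geq r\#P$, so the first term can be absorbed, and rearranging gives the claim. If $r<\delta^{-\eps/10}$, the hypothesis on $r$ forces $\delta W^2\leq1$. Also $r^{(n+1)/(n-1)}\leq\delta^{-3\eps/10}$, so Lemma \ref{double} gives the claim.
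\end{proof}

\section{Counterexample}\label{example-sec}

Here we prove Theorem \ref{main}(b). Let $\xi:=2^{1/3}$ and $\delta:=M^{-6}$, where $M$ is a large power of $4$. Fix a small $\eta>0$ and an integer $J\sim\delta^{-\eta}$. Our lines have the form
\begin{equation}\label{param}
\ell(t)=V+t(U+\xi V)=t(U+\rho V),\qquad\rho:=\xi+1/t,
\end{equation}
with $U,V\in\R^d$. Thus the direction of $\ell$ is $U+\xi V$, while the slice at time $t$ is a dilate of the set of sums $U+\rho V$.

All lines get the same set of times $S$. It is the union of the dyadic intervals of length $\delta^{1/2}$ that contain the numbers $1/(\rho_0-\xi)$, for $\rho_0\in J^{-1}\Z\cap[3,4)$. These $J$ numbers are $\gtrsim1/J$ apart. So $|S|=J\delta^{1/2}$, and \eqref{two-ends} holds with $\sigma=2\eta$. For $t\in S$ we have
\begin{equation}\label{near}
\rho=\rho_0+h,\qquad\rho_0\in J^{-1}\Z\cap[3,4),\qquad|h|\lesssim M^{-3}.
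\end{equation}

\begin{lemma}\label{block}
There is a bounded family of $\delta^{-2}$ pairs $(U,V)\in\R^2\times\R^2$ with the following properties. Every $\delta$-ball contains $U+\xi V$ for only $O(1)$ pairs. For every $\rho$ as in \eqref{near}, the $\delta$-neighbourhood of the set of sums $U+\rho V$ has area $O(J^4\delta^{2/3})$.
\end{lemma}

\begin{proof}
Take $U:=(v_1,v_2+e)$ and $V:=(v_2-e,v_3)$, where
$$v=M^{-2}\alpha+M^{-4}\beta,\qquad e=M^{-6}m,$$
and $\alpha\in\{1,\dots,M^2\}^3$, $\beta\in\{1,\dots,M\}^3$, $m\in\{1,\dots,M^3\}$. There are $M^{12}=\delta^{-2}$ choices. Put $\Phi_\rho(v):=(v_1+\rho v_2,\,v_2+\rho v_3)$ and $q_\rho(v):=v_1+2\rho v_2+\rho^2v_3$. Then
\begin{equation}\label{twist}
U+\rho V=\Phi_\rho(v)+e(-\rho,1),\qquad(1,\rho)\cdot(U+\rho V)=q_\rho(v).
\end{equation}

We claim that every non-zero $z\in\Z^3$ satisfies
\begin{equation}\label{dioph}
|\Phi_\xi(z)|\gtrsim|z|^{-1/2},\qquad|q_\xi(z)|\gtrsim|z|^{-2}.
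\end{equation}
Non-zero elements of $\Z[\xi]$ have norm at least $1$ in absolute value. Applied to $q_\xi(z)$, this gives the second bound. For the first, apply it to $z_1-\xi z_2+\xi^2z_3$. The complex conjugates of this number are
$$z_1-\xi\zeta z_2+\xi^2\zeta^2z_3=(z_1+\xi z_2)+\xi\zeta^2(z_2+\xi z_3),\qquad\zeta=e^{\pm2\pi i/3},$$
so that $1\lesssim|z|\,|\Phi_\xi(z)|^2$.

Suppose that $U+\xi V$ is known up to $\delta$. Then $\Phi_\xi(\alpha)$ is known up to $O(M^{-1})$, and \eqref{dioph} leaves $O(1)$ choices for $\alpha$. Given $\alpha$, the second identity in \eqref{twist} determines $q_\xi(\beta)$ up to $O(M^{-2})$, which leaves $O(1)$ choices for $\beta$. Then there are $O(1)$ choices for $m$. This proves the first property.

Now let $\rho=\rho_0+h$ be as in \eqref{near}, and put $p:=M^{-2}\Phi_{\rho_0}(\alpha)$. This is a bounded element of $(JM^2)^{-1}\Z^2$, so it takes $O(J^2M^4)$ values. We have
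$$U+\rho V-p=hM^{-2}(\alpha_2,\alpha_3)+M^{-4}\Phi_{\rho_0}(\beta)+e(-\rho_0,1)+O(\delta).$$
This vector has length $O(M^{-3})$, and
$$(1,\rho_0)\cdot(U+\rho V-p)=hp_2+M^{-4}q_{\rho_0}(\beta)+O(\delta).$$
The essential point is that the first term on the right depends on $\alpha$ only through $p$. Since $q_{\rho_0}(\beta)$ takes $O(J^2M)$ values, the sums $U+\rho V$ lie in $O(J^4M^5)$ rectangles of dimensions $O(M^{-3})\times O(M^{-6})$. Their $\delta$-neighbourhoods have total area $O(J^4M^{-4})=O(J^4\delta^{2/3})$.
\end{proof}

When $d$ is odd we also need a one-dimensional family. Put $N:=M^{3/2}=\delta^{-1/4}$, and restrict to those $M$ for which some continued fraction convergent of $\xi$ has its denominator in $[N,8N)$. There are infinitely many such $M$. For them, $|z_1+\xi z_2|\gtrsim1/N$ whenever $z\in\Z^2$ is non-zero and $|z_2|<N$. Take
$$U:=\alpha/N+\delta m,\qquad V:=\beta/N,\qquad\alpha,\beta\in\{1,\dots,N\},\quad m\in\{1,\dots,N^2\}.$$
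There are $1/\delta$ pairs. The numbers $(\alpha+\xi\beta)/N$ are $\gtrsim N^{-2}$ apart, so every $\delta$-interval contains $U+\xi V$ for $O(1)$ pairs. Under \eqref{near} we have $U+\rho V\in(JN)^{-1}\Z+O(N^{-2})$. So the $\delta$-neighbourhood of these sums has length $O(J\delta^{1/4})$.

\begin{proof}[Proof of Theorem \ref{main}(b)]
Take the Cartesian product of $\lfloor d/2\rfloor$ copies of the family in Lemma \ref{block}, together with the one-dimensional family if $d$ is odd. Among the resulting lines \eqref{param} there is a separated family $\LL$ with $\#\LL\sim\delta^{-d}$, so that $\sum_\ell|Y(\ell)|\sim|S|$. Every slice of $E$ has measure $O(J^{2d}\delta^{\theta_n/2})$. Therefore
\begin{equation}\label{small}
|E|\lesssim\delta^{\theta_n/2-2d\eta}\sum_{\ell\in\LL}|Y(\ell)|.
\end{equation}
The shading has density $\delta^{1/2}$. So \eqref{te} fails for small $\delta$ once $\eps+2d\eta<(\theta_n-\theta)/2$. Finally, $\theta_n>\frac{n-1}{2}$ for all $n\geq3$.
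\end{proof}

For $n=3$ and $\tau=\delta^{1/2}$, the bound \eqref{small} also proves the last assertion of Theorem \ref{main}(c).

\section{Segments}\label{segment-sec}

It remains to prove the inequality in Theorem \ref{main}(c). From now on $n=3$. We use the Kakeya theorem inside each window of length $\tau$, to collect the segments into overfull planks. We then compare the planks that one line meets in three different windows.

\begin{theorem}[Wang--Zahl \cite{wz}; see also \cite{gwz}]\label{wz}
Let $\LL$ be a finite family of lines in $\R^3$, with repetitions allowed. Suppose that every convex set $B$ contains at most $m|B|\delta^{-2}$ of the tubes $T_\ell$. Then $\sum_\ell|T_\ell|\lessapprox m\,|\bigcup_\ell T_\ell|$.
\end{theorem}

(The case of general $m$, and of repeated tubes, reduces to the case $m\lessapprox1$ by keeping each tube with probability about $1/m$.)

Put $\mu:=\sum_\ell|Y(\ell)|/|E|$. If (c) fails, there is a sequence of configurations with $\delta\to0$ and
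$$\mu=\delta^{-\kappa+o(1)},\qquad\tau=\delta^{g+o(1)},\qquad\kappa>4g/3.$$

\begin{lemma}\label{planks}
We have $g>0$. After applying an invertible linear map of $\R^2$ to $x$ and $y$, we can find numbers $a,b,N\geq0$, a random line $\ell\in\LL$, a random variable $\Gamma$, and bounded real functions $t=t(\Gamma)$, $\omega=\omega(\Gamma)$ with the following properties.
\begin{itemize}
\item[(i)] $\HH(\ell|\Gamma)\geq\kappa+N-2a-b-2g-o(1)$.
\item[(ii)] For $0\leq j\leq a+b+g$, every cube of side $\delta^j$ in $\R^4$ contains at most $\delta^{2j-N-o(1)}$ lines of $\LL$.
\item[(iii)] $\Gamma$ determines the four numbers
$$y_1,\qquad(\omega,1)\cdot y,\qquad x_1+ty_1,\qquad(\omega,1)\cdot(x+ty)$$
up to errors $\delta^{a-o(1)}$, $\delta^{a+b-o(1)}$, $\delta^{a+g-o(1)}$, $\delta^{a+b+g-o(1)}$ respectively.
\item[(iv)] Let $\Gamma'$ be a conditionally independent copy of $\Gamma$ given $\ell$. With probability $1-o(1)$ we have $|t-t'|\geq\delta^{o(1)}$ and, if $b>0$, also $|\omega-\omega'|\geq\delta^{o(1)}$.
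\end{itemize}
\end{lemma}

\begin{proof}
A \emph{segment} is the part of a tube $T_\ell$ that lies over a dyadic interval $I\subseteq S_\ell$ of length $\tau$. Let $t$ be the left endpoint of $I$. Sort the segments into classes according to $I$ and to the dyadic square of side $\tau$ that contains $\ell(t)$. The classes occupy boundedly overlapping balls of radius $O(\tau)$, and dilation by $1/\tau$ turns each class into a family of $\delta/\tau$-tubes.

In each dilated class, repeatedly remove a \emph{group} of at least $m|B|(\tau/\delta)^2$ tubes contained in a convex set $B$, for as long as a non-empty group exists. By Theorem \ref{wz}, the segments left over have total volume $\lessapprox m|E|$. So for a suitable $m=\delta^{o(1)}\mu$, at least half of all segments belong to groups.

Given a group, let $B_0,B_1\subset\R^2$ be the convex hulls of the bottom and top faces of its dilated tubes. The middle section of the closure of $B$ contains $\frac12(B_0+B_1)$. Enclose this set in a rectangle of comparable area, with sides $\alpha\geq\beta$ and with unit vector $\nu$ along the short side. Then $\delta/\tau\lesssim\beta\leq\alpha\lesssim1$ and $|B|\gtrsim\alpha\beta$. So the group has
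\begin{equation}\label{group-size}
\gtrsim m\alpha\beta\tau^2\delta^{-2}
\end{equation}
members. Both $B_0$ and $B_1$ fit in translates of twice the rectangle, so any two members satisfy
\begin{equation}\label{group-shape}
\begin{aligned}
|y-y'|&\lesssim\alpha,&|\nu\cdot(y-y')|&\lesssim\beta,\\
|\ell(t)-\ell'(t)|&\lesssim\tau\alpha,\qquad&|\nu\cdot(\ell(t)-\ell'(t))|&\lesssim\tau\beta.
\end{aligned}
\end{equation}
Since $\LL$ is separated, the group has $O(\alpha\beta\delta^{-2})$ members. Hence $\kappa\leq2g$, and so $g>0$.

By pigeonholing, we keep only groups with one pair of dyadic sizes $\alpha,\beta$. We then discard lines that have lost too many segments. A proportion $\delta^{o(1)}$ of all segments remains, and each remaining line retains a proportion $\delta^{o(1)}$ of its own segments.

Fix a dyadic subdivision of the unit circle, and put $\eta:=(\log\frac1\delta)^{-1/2}$. For each line choose a dyadic arc $\Omega$, of length between $\beta/(10\alpha)$ and $1$, that maximizes $|\Omega|^{-\eta}$ times the number of its segments with $\nu\in\Omega$. Keep only those segments. This costs a factor $O(\delta^{-\eta})=\delta^{-o(1)}$. By maximality, a dyadic subarc $\Omega'$ of length at least $\beta/(10\alpha)$ carries a proportion at most
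\begin{equation}\label{broad}
(|\Omega'|/|\Omega|)^\eta
\end{equation}
of the segments kept on that line. Pigeonhole so that all the arcs have the same length $\phi$. A group now determines the arc of each of its surviving members. By \eqref{group-size}, there is an arc $\Omega$ whose lines have at least $\delta^{o(1)}\mu\alpha\beta\tau^2\delta^{-2}$ surviving segments for each group that they meet, on average. Choose one of these segments uniformly at random, and let $\ell$ be its line and $\Gamma$ its group.

Rotate $\R^2$ so that $\Omega$ is centred at $(0,1)$. Write $\nu=(\sin\psi,\cos\psi)$ and $\omega:=\phi^{-1}\tan\psi$, and divide the second coordinate by $\phi$. Define $a,b,N$ by
$$\alpha=\delta^{a+o(1)},\qquad\beta/\phi=\delta^{a+b+o(1)},\qquad\phi\delta^{-2}=\delta^{-N+o(1)}.$$
Since $\ell$ and $\Gamma$ determine the segment, (i) follows from the choice of $\Omega$. Property (iii) restates \eqref{group-shape}. In the old coordinates, the directions in a cube of side $\delta^j$ lie in a $\delta^j\times\phi\delta^j$ rectangle. For $j\leq a+b+g$ its short side is at least $\delta^{o(1)}\beta\tau\geq\delta^{1+o(1)}$, and (ii) follows.

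For (iv), fix $v>0$. By \eqref{two-ends}, the probability that $|t-t'|\leq\delta^v$ is at most $\delta^{\sigma\min(v,g)-o(1)}=o(1)$. If $v<b$, then \eqref{broad} shows that $|\omega-\omega'|\leq\delta^v$ with probability $O(\delta^{v\eta})=o(1)$. Now let $v$ tend to zero slowly.
\end{proof}

Let $\Gamma_1,\Gamma_2,\Gamma_3$ be conditionally independent copies of $\Gamma$ given $\ell$, with parameters $t_i,\omega_i$. We linearize one range of scales at a time, as in \cite{hs} and \cite{guth}. Fix a small $h>0$, and let $\Theta$ be the list of the six numbers $[t_i]_h$, $[\omega_i]_h$. Then $\HH(\Theta)\leq6h+o(1)$. Put
$$R(j):=\HH(\ell\,|\,[\ell]_j,\Theta),\qquad p:=\min(b,g),\qquad q:=\max(b,g).$$

\begin{lemma}\label{three-windows}
Let $0<j'-j\leq h$ and $D:=R(j)-R(j')$. Then, up to an error $o(1)$,
$$\frac13\sum_{i=1}^3\HH\bigl([\ell]_{j'}\,\big|\,[\ell]_j,\Theta,\Gamma_i\bigr)\leq
\begin{cases}
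D/3&\hbox{if }[j,j']\subseteq[a,a+p],\\
D/2&\hbox{if }[j,j']\subseteq[a+p,a+q],\\
(2D+j'-j)/3&\hbox{if }[j,j']\subseteq[a+q,a+p+q].
\end{cases}$$
\end{lemma}

\begin{proof}
Condition on $[\ell]_j$ and $\Theta$. By (iv) we may assume that the rounded $t_i$ are $\delta^{o(1)}$-separated, and likewise the rounded $\omega_i$ if $b>0$; the other values of $\Theta$ contribute $o(1)$. Let $Z:=\delta^{-j}(\ell-[\ell]_j)$, a bounded vector in $\R^4=\R^2\otimes\R^2$. We take the entropies of $Z$, and of linear forms in $Z$, at resolution $\delta^{j'-j}$. The average of $\HH(Z)$ over the conditioning is $D+o(1)$. A change of basis with distortion $\delta^{-o(1)}$ alters these entropies by $o(1)$.

Consider the forms
$$L_i:=(\omega_i,1)\cdot(x+t_iy),\qquad L_i':=(\omega_i,1)\cdot y,\qquad L_i'':=x_1+t_iy_1.$$
By (iii), $\Gamma_i$ determines $L_i(Z)$ up to $\delta^{j'-j-o(1)}$. The same is true of $L_i'(Z)$ if $j'\leq a+b$, and of $L_i''(Z)$ if $j'\leq a+g$. Replacing $t_i,\omega_i$ by their rounded values changes these numbers by $O(\delta^h)$, which is harmless. We do this, so that the forms are no longer random.

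In the first range, $\Gamma_i$ determines all three forms. Their common kernel is spanned by $w_i:=(-t_i,1)\otimes(1,-\omega_i)$. The form $(1,t_2)\otimes(\omega_3,1)$ annihilates $w_2$ and $w_3$, and its value at $w_1$ is $(t_2-t_1)(\omega_3-\omega_1)$. By symmetry, $w_1,w_2,w_3$ extend to a basis with distortion $\delta^{-o(1)}$. Let $Z_1,\dots,Z_4$ be the coordinates of $Z$ in this basis. Then, up to $o(1)$,
$$\sum_{i=1}^3\HH(Z|\Gamma_i)\leq\sum_{i=1}^3\HH\bigl(Z_i\,|\,(Z_k)_{k\neq i}\bigr)\leq\HH(Z).$$

In the second range, $\Gamma_i$ determines $\pi_i(Z)$, where $\pi_i:=(L_i,L_i')$ if $b>g$ and $\pi_i:=(L_i,L_i'')$ if $g>b$. Any two of the $\pi_i(Z)$ determine $Z$. In the first case this is because the $\omega_i$ are separated, and in the second because the $t_i$ are. Thus $\HH(\pi_i(Z))$ is at least $\HH(Z)/2$ on average over $i$, and we use $\HH(Z|\Gamma_i)\leq\HH(Z)-\HH(\pi_i(Z))$.

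The third range is non-trivial only if $b>0$. The forms $L_i=(1,t_i)\otimes(\omega_i,1)$ then extend to a basis with distortion $\delta^{-o(1)}$, by the argument used for the $w_i$. Hence $\HH(Z)\leq\sum_i\HH(L_i(Z))+j'-j$, and we use $\HH(Z|\Gamma_i)\leq\HH(Z)-\HH(L_i(Z))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
By (iii), $\Gamma_i$ determines $[\ell]_a$ up to $\delta^{-o(1)}$ possibilities. Cut each of the three ranges into steps of length at most $h$, apply the chain rule, and sum Lemma \ref{three-windows}. Up to $o(1)$, we obtain
\begin{align*}
\HH(\ell|\Gamma)-6h&\leq\frac13\sum_{i=1}^3\HH(\ell|\Gamma_i,\Theta)\\
&\leq\frac{R(a)-R(a+p)}{3}+\frac{R(a+p)-R(a+q)}{2}\\
&\qquad+\frac{2\bigl(R(a+q)-R(a+p+q)\bigr)+p}{3}+R(a+p+q)\\
&=\frac{R(a)}{3}+\frac{R(a+p)}{6}+\frac{R(a+q)}{6}+\frac{R(a+p+q)}{3}+\frac p3.
\end{align*}
By (ii), $R(j)\leq N-2j+o(1)$ for each of these four values of $j$. Since $p+q=b+g$, the last line is at most $N-2a-b-g+p/3+o(1)$. Compare this with (i) and let $h\to0$. The result is
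$$\kappa\leq g+p/3\leq4g/3,$$
a contradiction.
\end{proof}

\end{document}
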